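\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VZG}{\mathrm{V}(\ZZ G)}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Rational conjugacy of finite groups of units]
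{Rational conjugacy of finite groups of units in the integral group
rings of the groups $\PSL(2,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be any prime power and $G=\PSL(2,q)$. We prove that every
finite group of units of augmentation $1$ in $\ZZ G$ is conjugate to a
subgroup of $G$ by a unit of $\QQ G$. Thus all three conjectures of
Zassenhaus hold for these groups. On the way it is shown, for an
arbitrary finite group $G$, that a unit of prime order and augmentation
$1$ in $\ZZ G$ is conjugate in $\QQ G$ to an element of $G$, and that
the Prime Graph Question has an affirmative answer.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $\VZG$ the group of units of augmentation
$1$ in $\ZZ G$. Zassenhaus conjectured that each torsion element of
$\VZG$ is \emph{rationally conjugate}, that is, conjugate by a unit of
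$\QQ G$, to an element of $G$. This is known as (ZC1). The corresponding
statements for subgroups of order $\abs{G}$, and for all finite
subgroups, are (ZC2) and (ZC3). Weiss \cite{Wei} proved (ZC3) for
nilpotent groups. In general (ZC1) fails \cite{EM18}, and a finite
subgroup of $\VZG$ need not even be isomorphic to a subgroup of $G$
\cite{Her01}. A survey is given in \cite{MR}.

Among the nonsolvable groups, most attention has gone to
$G=\PSL(2,q)$, with $q$ a power of a prime $p$. Hertweck, H\"ofert and
Kimmerle \cite{HHK} proved that the finite $2$-subgroups of $\VZG$, and
the composition factors of all its finite subgroups, are isomorphic to
subgroups of $G$. They asked whether a torsion unit of order divisible by
$p$ has order $p$, whether units of order $p$ are rationally conjugate to
group elements, and whether finite $p$-groups of units are abelian.

Since then, Margolis \cite{Mar} has proved (ZC1) for units of prime power
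order prime to $p$, and (ZC3) for subgroups of prime power order when
$p=2$ or $q=p$. Margolis, del R\'{\i}o and Serrano \cite{MRS} proved
(ZC1) for units of order prime to $2q$. B\"achle and Margolis \cite{BM15}
answered the question on $p$-groups for $q=p^3$, and Eisele and Margolis
\cite{EM24} excluded units of order $2p$ for $q\equiv\pm3\pmod 8$. All of
(ZC1) was known for some small $q$ \cite[Theorem~C]{BM19}, for Fermat and
Mersenne primes \cite{MRS}, and for $q\in\{p,p^2\}$ when $q-1$ or $q+1$
is four times a prime \cite{EM22}. For simple groups of the series, we
know of proofs of (ZC3) only for $A_5$ \cite{DJP} and $\PSL(2,7)$
\cite{HHK}.

We prove (ZC3) for $\PSL(2,q)$, for every $q$ (Theorem~\ref{main}). This
contains the two theorems of \cite{HHK} and answers its three questions.
The classification theorems for simple groups used there are not needed.

In \S\,\ref{sec:prime} the group $G$ is arbitrary. We show that units of
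prime order are rationally conjugate to group elements
(Theorem~\ref{prime}). We also show that $G$ has an element of order
$pr$, for distinct primes $p$ and $r$, whenever $\VZG$ has one
(Corollary~\ref{PQ}); this answers Kimmerle's Prime Graph Question
\cite{Kim}. Both statements were known when a Sylow subgroup for the
prime concerned has prime order \cite{EM22,CM}. The idea is to decompose
the $p$-adic double action module into indecomposable summands. A
cohomological argument shows that each summand sees at most one
conjugacy class of elements of order dividing $p$, and only one summand
has fixed points under $G$.

In \S\,\ref{sec:torsion} this is combined with the method of \cite{MRS}
to prove (ZC1) for $\PSL(2,q)$. In \S\,\ref{sec:pgroups} we show that a
finite $p$-group of units induces a map of cohomology rings which, up to
nilpotent elements, comes from an embedding into $G$. Arbitrary finite
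groups of units are treated in \S\,\ref{sec:all}.

We write $\sim$ for rational conjugacy; on $G$ this is ordinary
conjugacy. The partial augmentation $\eps_g(u)$ is the sum of the
coefficients of $u$ on the class of $g$. The following standard facts
hold for any finite group $G$, any finite subgroup $H$ of $\VZG$ and any
$u\in H$.
\begin{enumerate}
\item[(F1)] The order and the exponent of $H$ divide those of $G$
(\cite[Lemma~(37.3)]{Seh}, \cite[Corollary~4.1]{CL}).
\item[(F2)] If $u\ne1$ then $\eps_1(u)=0$ (Berman--Higman). If
$\eps_g(u)\ne0$ then the order of $g$ divides that of $u$
\cite[Theorem~2.3]{Her07}.
\item[(F3)] If $\varphi\colon H\to G$ is an embedding with
$\chi(h)=\chi(\varphi(h))$ for all $h\in H$ and all ordinary characters
$\chi$ of $G$, then $\varphi$ is conjugation by a unit of $\QQ G$
\cite[Lemma~(37.6)]{Seh}.
\item[(F4)] If $u$ is $p$-regular, and $\chi$ is the Brauer character of
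a representation of $G$ in characteristic $p$, then the Brauer character
value of $u$ in this representation is $\sum\eps_g(u)\chi(g)$, summed
over the $p$-regular classes \cite[Theorem~3.2]{Her07}.
\end{enumerate}
For (F2) and (F4) see also \cite[Theorem~2.1]{MRS}.

\section{Units of prime order in $\ZZ G$}\label{sec:prime}

In this section $G$ is any finite group, $p$ is a prime, $R$ is the ring
of $p$-adic integers and $k$ is an algebraic closure of $\FF_p$. For a
finite subgroup $H$ of $\VZG$, the double action module is $M=RG$, with
$H\times G$ acting by $(h,g)m=hmg^{-1}$. Its character has the value
$\abs{C_G(g)}\,\eps_g(h)$ at $(h,g)$. For an $R[H\times G]$-lattice $L$
with character $\chi_L$, and a union $\cC$ of conjugacy classes of $G$,
put
\[ \eps_{\cC}(h,L)=\frac1{\abs G}\sum_{g\in\cC}\chi_L(h,g). \]
Then $\eps_{\cC}(h,M)$ is the sum of the coefficients of $h$ on $\cC$,
and $\eps_G(h,L)$ is the trace of $h$ on the fixed points $L^G$.

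Let $u\in\VZG$ have finite order $n$ divisible by $p$, and put
$U=\gen u$ and $v=u^{n/p}$. Write $M=L_1\oplus\dots\oplus L_t$ with
indecomposable $R[U\times G]$-lattices $L_i$. Since $M^G$ is the trivial
$U$-lattice $R$, we may assume that
\begin{equation}\label{fix}
L_1^G=M^G\qquad\text{and}\qquad L_i^G=0\quad\text{for }i>1.
\end{equation}
Let $y\in H^2(U,R)$ be the class of the exact sequence
\begin{equation}\label{period}
0\to R\to RU\xrightarrow{\,u-1\,}RU\to R\to0,
\end{equation}
and let $y_0$ be its restriction to $\gen v$. For $i>0$ the group
$H^{2i}(\gen v,R)$ has order $p$ and is generated by $y_0^i$. Given
$x\in H^{2i}(G,R)$ and $z\in G$ with $z^p=1$, define
$x[z]\in\{0,\dots,p-1\}$ by requiring that $x[z]y_0^i$ be the pullback of
$x$ along $v\mapsto z$. Cohomology classes of a factor of a direct
product are tacitly inflated to the product.

We say that $z\in G$ is \emph{attached} to a lattice $L$ if $z^p=1$ and
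$L$ is not projective over $\Delta_z=\gen{(v,z)}$. The next lemma is in
the spirit of Carlson's theorem \cite{Car} that the variety of an
indecomposable module is connected.

\begin{lemma}\label{key}
Let $L$ be one of the lattices $L_1,\dots,L_t$.
\begin{enumerate}
\item[(a)] If $z$ is attached to $L$ and $x\in H^{2i}(G,R)$, $i>0$, then
the image of $x-x[z]y^i$ in $\Ext^*_{R[U\times G]}(L,L)$ is nilpotent.
\item[(b)] Any two elements attached to $L$ are conjugate in $G$.
\item[(c)] Let $w\in U$ with $w^j=v$. If $\chi_L(w,g)\ne0$, then the
$p$-part of $g^j$ is attached to $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Tate cohomology ring
$\cE^*=\hat H^*(U\times G,\End_R(L))$. The lattice $\End_R(L)$ is
projective over $G$, and $RU$ is the permutation module on the cosets of
$G$. So the middle terms of \eqref{period} become projective over
$U\times G$ when tensored with $\End_R(L)$. Hence multiplication by $y$
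is bijective on $\cE^*$, and the image of $y$ is a central unit of
$\cE^*$.

Let $z$ be attached to $L$. Then the ring $\hat H^0(\Delta_z,\End_R(L))$
is nonzero, by Higman's criterion. So $\cE^0$ is nonzero, and as a
quotient of $\End_{R[U\times G]}(L)$ it is a finite local ring. The
element $xy^{-i}-x[z]$ of $\cE^0$ restricts to zero on $\Delta_z$. It is
therefore not a unit, and so is nilpotent. This proves (a), as Tate
cohomology and ordinary cohomology agree in positive degrees.

If $z'$ is also attached to $L$, then $x[z]-x[z']$ lies in the maximal
ideal of $\cE^0$, so $x[z]=x[z']$. We apply this to the Chern classes
$c_i$ of a complex representation of $G$. The class $y_0$ is the first
Chern class of a faithful linear character $\lambda$ of $\gen v$. If
$\lambda(v)^j$ has multiplicity $m_j$ as an eigenvalue of $z$ in the
representation, then the Whitney sum formula gives
\[ 1+\sum_{i>0}c_i[z]X^i=\prod_{j=1}^{p-1}(1+jX)^{m_j}
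\quad\text{in }\FF_p[X]. \]
This polynomial determines $m_1,\dots,m_{p-1}$, and the degree of the
representation then determines $m_0$. So every character of $G$ has the
same value at $z$ and $z'$, which proves (b).

Finally, let $z$ be the $p$-part of $g^j$ in (c). A lattice for a cyclic
group is projective as soon as it is projective over the subgroup of
order $p$, and then its character vanishes on $p$-singular elements. So
$L$ is not projective over the subgroup of order $p$ of $\gen{(w,g)}$.
This subgroup lies in $\gen{(v,z)}$, and it does not lie in $G$, over
which $L$ is projective. Hence $z^p=1$ and the subgroup is $\Delta_z$.
\end{proof}

\begin{theorem}\label{prime}
Let $G$ be a finite group, let $u\in\VZG$ have finite order $n$, and let
$p$ be a prime divisor of $n$. Then $u^{n/p}$ is rationally conjugate to
an element $z$ of $G$. Moreover, for $x\in G$,
\[ \sum_{g^{n/p}\sim x}\eps_g(u)=
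\begin{cases}1&\text{if }x\sim z,\\0&\text{otherwise,}\end{cases} \]
where $g$ runs over representatives of conjugacy classes.
\end{theorem}

\begin{proof}
Let $(w,j)$ be $(v,1)$ or $(u,n/p)$. By \eqref{fix} we have
$\eps_G(w,L_1)=1$, and $\eps_G(w,L_i)=0$ for $i>1$. In particular, some
element $z$ is attached to $L_1$, by Lemma~\ref{key}(c). Let $\cC$ be the
set of all $g\in G$ such that the $p$-part of $g^j$ is conjugate to $x$.
By Lemma~\ref{key}(b) and (c), the support of $g\mapsto\chi_{L_i}(w,g)$
is either contained in $\cC$ or disjoint from it. For $i=1$ the former
happens exactly when $x\sim z$. Hence $\eps_{\cC}(w,M)$ is $1$ if
$x\sim z$, and $0$ otherwise.

By (F2), only classes of elements $g$ with $g^{jp}=1$ contribute to
$\eps_{\cC}(w,M)$. For $w=u$ we obtain the stated formula. For $w=v$ we
see that $v$ and $z$ have the same partial augmentations. So $z\ne1$, and
all characters agree at $v$ and $z$. By Galois conjugation they agree at
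$v^i$ and $z^i$ for all $i$, and $v\sim z$ by (F3).
\end{proof}

\begin{corollary}\label{PQ}
Let $G$ be a finite group and let $p$ and $r$ be distinct primes. If
$\VZG$ has an element of order $pr$, then so has $G$.
\end{corollary}

\begin{proof}
Let $u$ have order $pr$. By Theorem~\ref{prime} with $x=1$, the
coefficients of $u$ sum to $0$ on $\{g:g^r=1\}$, and likewise on
$\{g:g^p=1\}$. By (F2) they sum to $1$ on the elements of order $pr$.
\end{proof}

To pass from single units to groups of units, we use a map of cohomology
rings. Let $H$ be a finite subgroup of $\VZG$ and put
$\bar M=k\otimes_RM$. This module is free over $G$, and $\bar M^G$ is
spanned by the sum $\iota$ of the elements of $G$. By the
Lyndon--Hochschild--Serre spectral sequence, $H^*(H\times G,\bar M)$ is a
free $H^*(H,k)$-module with basis $\iota$. So
\begin{equation}\label{alpha}
x\cdot\iota=\alpha_H(x)\cdot\iota
\end{equation}
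defines a homomorphism of graded algebras
$\alpha_H\colon H^*(G,k)\to H^*(H,k)$. It is defined over $\FF_p$ and is
compatible with restriction to subgroups of $H$.

For an elementary abelian $p$-group $A$, put $V_A=k\otimes_{\FF_p}A$. The
algebra $k[V_A]$ of polynomial functions is naturally a subalgebra of
$H^*(A,k)$, complementary to the nilradical. The linear forms lie in
degree $1$ if $p=2$. For odd $p$ they lie in degree $2$, where they are
spanned by the first Chern classes.

Suppose that $G$ has an elementary abelian Sylow $p$-subgroup $E$, and
let $W$ be the $p'$-group $N_G(E)/C_G(E)$. By a theorem of Swan
\cite{Swa}, restriction identifies the cohomology of $G$, with
coefficients in $R$ or $k$, with the $W$-invariant cohomology of $E$. So
$k[V_E]^W\subseteq H^*(G,k)$. For an elementary abelian $p$-subgroup $P$
of $\VZG$, the map $\alpha_P$, taken modulo nilpotent elements, gives a
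graded homomorphism
\[ k[V_E]^W\to k[V_P],\qquad f\mapsto f^\alpha. \]

\begin{lemma}\label{value}
If $h\in P$, $z\in E$ and $h\sim z$, then $f^\alpha(h)=f(z)$ for all
$f\in k[V_E]^W$.
\end{lemma}

\begin{proof}
We may assume that $P=\gen h\ne1$, and that $f$ is homogeneous of
positive degree with coefficients in $\FF_p$. If $p=2$ we may also
replace $f$ by $f^2$. Then $f$ is a polynomial in first Chern classes.
Averaging over $W$ shows that it is the reduction of some
$x\in H^{2i}(G,R)$. Take $u=v=h$ above. By the proof of
Theorem~\ref{prime}, $z$ is attached to $L_1$. Since
$\iota\in k\otimes L_1$, Lemma~\ref{key}(a) shows that
$\alpha_P(f)-x[z]y^i$ is nilpotent. It lies in $H^{2i}(P,k)=ky^i$, so it
is zero. Thus $\alpha_P(f)$ is the pullback of $f$ along $h\mapsto z$.
\end{proof}

\begin{proposition}\label{abelian}
If the Sylow $p$-subgroups of $G$ are elementary abelian, then so is every
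finite $p$-subgroup $P$ of $\VZG$.
\end{proposition}

\begin{proof}
By (F1) the exponent of $P$ divides $p$. Suppose that $P$ is not abelian.
Then $p$ is odd, and some commutator $c=[a,b]\ne1$ is central in $P$. Put
$Z=\gen c$, and let $y$ be a nonzero linear form on $V_Z$. Choose a
linear form on $V_E$ which vanishes at no nontrivial element of $E$, and
let $f$ be the product of its $N=\abs W$ translates under $W$. By
Theorem~\ref{prime} and Lemma~\ref{value}, $\alpha_P(f)$ restricts to
$\gamma y^N$ on $Z$, with $\gamma\ne0$.

We use a familiar device for central subgroups (cf.\ \cite{BH}). Pull
$\alpha_P(f)$ back along the multiplication map $Z\times P\to P$, and
write the component in $H^{2N-2}(Z,k)\otimes H^2(P,k)$ as
$y^{N-1}\otimes x$. On $Z\times Z$ the pullback is
$\gamma(y\otimes1+1\otimes y)^N$, so $x$ restricts to $N\gamma y\ne0$ on
$Z$. Hence restriction $H^2(P,\FF_p)\to H^2(Z,\FF_p)$ is nonzero. This
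means that $P$ has a central extension by a group of order $p$ in which
the preimages of $c$ have order $p^2$.

Let $\tilde a,\tilde b$ be preimages of $a,b$, and put
$\tilde c=[\tilde a,\tilde b]$. Both $\tilde a^p$ and
$[\tilde c,\tilde a]$ lie in the central kernel. So
$1=[\tilde a^p,\tilde b]=\tilde c^{\,p}[\tilde c,\tilde a]^{p(p-1)/2}
=\tilde c^{\,p}$, a contradiction.
\end{proof}

\section{Torsion units in $\ZZ[\PSL(2,q)]$}\label{sec:torsion}

From now on $G=\PSL(2,q)$, where $q$ is a power of $p$. The element
orders of $G$ are $p$ and the divisors of the two coprime numbers
$(q\pm1)/\gcd(2,q-1)$. Let $\Theta_j$ be the $2j$th symmetric power of
the natural representation of $\SL(2,q)$, viewed as a representation of
$G$. We identify its eigenvalues with complex roots of unity, as is usual
for Brauer characters. For a $p$-regular $x\in G$ there is a root of unity
$\zeta_x$, of the same order as $x$, such that $\Theta_j(x)$ has the
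eigenvalues $\zeta_x^i$, $-j\le i\le j$. The pair $\zeta_x^{\pm1}$
determines the class of $x$.

We need one supplement to Theorem~\ref{prime}. Subscripts $r$ and $r'$
denote the $r$-part and the $r'$-part of an element or of a cyclic group.

\begin{lemma}\label{section}
Let $q$ be odd and let $r\ne p$ be an odd prime. Let $u\in\VZG$ be a
torsion unit with $u_r\ne1$, and let $x\in G$ have the same order as
$u_r$. Then $u$ and $u_r$ have the same sum of coefficients on
$\cC=\{g\in G:g_r\sim x\}$.
\end{lemma}

\begin{proof}
We use the notation of \S\,\ref{sec:prime} for the prime $r$. The fixed
points of $u_{r'}$ on $L_1$ form a nonzero direct summand, so $u$ and
$u_r$ act alike on $L_1$. It remains to show that $\eps_{\cC}(w,L)=0$ for
$w\in\{u,u_r\}$ and $L=L_i$, $i>1$. If $1$ is attached to $L$, this
follows from Lemma~\ref{key}(b) and (c), because $w^{n/r}=v$ and
$x^{n/r}\ne1$. So we may assume that $L$ is projective over $\gen v$, and
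hence over $U$. Then $(L\otimes Q)^Y$ is projective over $U$ for every
subgroup $Y$ of $G$ and every projective $RY$-lattice $Q$.

The group $A=C_G(x)$ is cyclic, and $D=N_G(A)$ is dihedral of order
$2\abs A$. The index of $D$ is prime to $r$, and $D\cap D^g$ is an
$r'$-group for $g\notin D$. So $R[G/D]$ is the sum of $R$ and a
projective lattice. As $L^G=0$, it follows that
$L^D\cong(L\otimes R[G/D])^G$ is projective over $U$.

Let $\sgn$ be the nontrivial lattice of rank one for $D/A$. Let $Q=RA_r$
be the projective $RD$-lattice on which $A_r$ acts by multiplication,
$A_{r'}$ acts trivially, and a chosen involution outside $A$ acts by
inversion. If $A_r=\gen a$, multiplication by $a-a^{-1}$ gives an exact
sequence
\[ 0\to\sgn\to Q\otimes\sgn\to Q\to R\to0. \]
Applying the exact functor $(L\otimes-)^D$, we see that
$(L\otimes\sgn)^D$ is projective over $U$. Hence so is
$L^A\cong L^D\oplus(L\otimes\sgn)^D$.

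Now $L'=L^{A_{r'}}$ is free over $A_r$, and its coinvariants under $A_r$
are isomorphic to $L^A$, which is free over $U_r$. By Nakayama's lemma and
a comparison of ranks, $L'$ is free over $U_r\times A_r$. Therefore
\[ \eps_{\cC}(w,L)=\frac1{\abs A}\sum_{s\in A_{r'}}\chi_L(w,xs)
=\frac{\chi_{L'}(w,x)}{\abs{A_r}}=0.\qedhere \]
\end{proof}

Two ideas in the next proof come from \cite{MRS}: looking at the first
$\Theta_d$ which distinguishes the unit from a group element, and using
divisibility by values of cyclotomic polynomials. The usual character
inequalities alone do not suffice for units of even order \cite{RS}.

\begin{theorem}\label{ZC1}
For $G=\PSL(2,q)$, every torsion unit $u$ in $\VZG$ is rationally
conjugate to an element of $G$.
\end{theorem}

\begin{proof}
We use induction on the order $n$ of $u$. If $p$ divides $n$, then $n=p$
by (F1) and Corollary~\ref{PQ}, and Theorem~\ref{prime} applies. So let
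$n$ be prime to $p$. The assertion is \cite[Theorem~1.1]{MRS} if $n$ is
odd, and \cite[Theorem~1]{Mar} if $n$ is a power of $2$. We may thus
assume that $n$ is even and has an odd prime divisor. In particular, $q$
is odd.

By Corollary~\ref{PQ}, each prime divisor of $n$ divides the even one of
the numbers $(q\pm1)/2$. By (F1) so does $n$, and $G$ has elements of
order $n$. By (F4) the Brauer character of $\Theta_1$ is real on $\gen u$.
By induction, $\Theta_1$ is faithful and of determinant $1$ on each Sylow
subgroup of $\gen u$. So $\Theta_1(u)$ has eigenvalues
$1,\zeta,\zeta^{-1}$, with $\zeta$ of order $n$. Changing the
identification of roots of unity by a Galois automorphism, we may assume
that $\zeta$ has argument $2\pi/n$. Choose $g\in G$ with $\zeta_g=\zeta$.
By induction, $u^i\sim g^i$ whenever $\gcd(i,n)>1$.

The elements $g^i$, $0\le i\le n/2$, represent the classes of elements of
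order dividing $n$. Put $a_i=\eps_{g^i}(u)$ and
\[ \delta(X)=\sum_{i=0}^{n/2}a_i(X^i+X^{-i})-X-X^{-1}\in\ZZ[X^{\pm1}]. \]
If $\delta$ vanishes on the group $\mu_n$ of $n$th roots of unity, then
$u$ and $g$ have the same partial augmentations, and $u\sim g$ by (F3).
Suppose that it does not, and let $d>0$ be least with
$\delta(\zeta^d)\ne0$. By Galois conjugation, $d$ divides $n$. Put
$m=n/d$ and $\omega=\zeta^d$. We have $\delta(1)=0$, and $\delta(\zeta)=0$
by the choice of $g$. Theorem~\ref{prime} gives
\begin{equation}\label{vanish}
\delta(\zeta^{n/r})=0\quad\text{for every prime divisor $r$ of $n$.}
\end{equation}
Hence $d>1$ and $m$ is composite.

For $\xi\in\mu_n$, let $\nu(\xi)$ be the multiplicity of $\xi$ as an
eigenvalue of $\Theta_d(u)$, minus its multiplicity for $\Theta_d(g)$.
The sum $\sum_\xi\nu(\xi)\xi^i$ is zero if $\gcd(i,n)>1$. For $i=1$ it is
$\delta(\zeta)+\dots+\delta(\zeta^d)=\delta(\omega)$, by (F4). Fourier
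inversion gives
\[ \nu(\xi)=\tfrac1n\Tr_{\QQ(\zeta)/\QQ}(\delta(\omega)\xi^{-1}). \]
So $\nu$ sums to zero on each coset of $\mu_r$, for every prime divisor
$r$ of $n$. Also, the set $\Sigma=\{\xi:\nu(\xi)<0\}$ is stable under all
automorphisms of $\QQ(\zeta)$ fixing $\delta(\omega)$. These include
complex conjugation and the automorphisms fixing $\omega$.

The eigenvalues of $\Theta_d(g)$ are distinct and lie in the arc
$\abs{\arg\xi}\le2\pi/m$. So $\Sigma$ lies in this arc, and $\nu=-1$ on
$\Sigma$. Taking $r=2$ gives $\nu(-\xi)=-\nu(\xi)$. Thus $\nu=1$ on
$-\Sigma$, and $\nu=0$ outside $\pm\Sigma$. It follows that
\begin{equation}\label{sum}
\delta(\omega)=-2\sum_{\xi\in\Sigma}\xi,
\end{equation}
so $\Sigma$ is not empty. As $m\ge4$, and $\Sigma=\bar\Sigma$ is disjoint
from $-\Sigma$, the set $\Sigma$ lies in the open right half-plane. For an
odd prime divisor $r$ of $n$, any coset of $\mu_r$ contains as many
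elements of $\Sigma$ as its negative does. Hence
\begin{equation}\label{pairs}
\text{$\Sigma$ splits into pairs $\{\xi,\xi'\}$ with $\xi/\xi'$ of order
$2r$.}
\end{equation}
In particular $\abs\Sigma$ is even, and so $1\notin\Sigma$.

Let $\xi\in\Sigma$, let $s^b$ be the exact power of a prime $s$ dividing
its order, and suppose that $s^b$ does not divide $m$. If $b\ge2$, all
elements of $\xi\mu_s$ are conjugate to $\xi$ over $\QQ(\omega)$. If
$b=1$, all but one of them are. These conjugates lie in an open
half-plane, so $b=1$ and $s\le3$. If $s=3$, the arc contains two points at
angle $2\pi/3$; then $m\le6$, and so $m=4$. Thus
$\Sigma\subseteq\mu_{12}$ if $m=4$, and
$\Sigma\subseteq\mu_{\operatorname{lcm}(2,m)}$ otherwise.

Suppose that $m=4$. The roots of unity with arguments $\pm\pi/6$ are
conjugate over $\QQ(\omega)$ to those with arguments $\pm5\pi/6$. So
$\Sigma$ consists of the two primitive sixth roots of unity. Their
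quotient has order $3$, contrary to \eqref{pairs}.

Suppose that $m>4$ is even. Then $\Sigma=\{\omega,\omega^{-1}\}$. By
\eqref{pairs}, $n$ has only one odd prime divisor $r$, and $m=4r$. Let $s$
be a prime divisor of $d$, so that $s\in\{2,r\}$. By \eqref{vanish} and
the minimality of $d$, the product $\Phi_r\Phi_{sm}$ of cyclotomic
polynomials divides $\delta$. Since
$\Phi_{sm}(X)=\Phi_m(X^s)\equiv\Phi_m(X)^s\pmod s$, the number
$\Phi_{sm}(\omega)$ is divisible by $s$ in $\ZZ[\omega]$. Since $\omega-1$
is a unit, $\Phi_r(\omega)$ is an associate of $\omega^r-1=\sqrt{-1}-1$.
So, by \eqref{sum},
\[ s(1-\sqrt{-1})\quad\text{divides}\quad2(1+\omega^2). \]
But $-\omega^2$ has order $r$, so $(1+\omega^2)^{r-1}$ is an associate of
$r$. Valuations above $2$ now exclude $s=2$, and valuations above $r$
exclude $s=r$.

Finally, suppose that $m$ is odd. Let $\eta$ be the root of unity with
argument $\pi/m$, so that $\Sigma\subseteq\{\eta^{\pm1},\eta^{\pm2}\}$.
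The only quotients of even order of these numbers are $\eta^{\pm1}$ and
$\eta^{\pm3}$. As $m$ is composite, \eqref{pairs} forces $m=3r$ for every
odd prime divisor $r$ of $n$. So $3$ divides $n$, and $m=9$. If $3$
divides $i$, then $\omega^i+\omega^{-i}$ is rational. If not, then
$(g^i)_3$ has the same order as $u_3$, and its class determines
$\omega^i+\omega^{-i}$. Since $u_3\sim g_3$, Lemma~\ref{section} gives
\[ \sum_{3\nmid i}a_i(\omega^i+\omega^{-i})=\omega+\omega^{-1}. \]
Hence $\delta(\omega)$ is rational, and $\Sigma$ is stable under all
automorphisms of $\QQ(\zeta)$. But $\eta$ and $\eta^2$ have the conjugates
$\eta^7$ and $\eta^8$, which lie in the left half-plane. So $\Sigma$ is
empty, a contradiction.
\end{proof}

\section{Finite $p$-groups of units in $\ZZ[\PSL(2,q)]$}
\label{sec:pgroups}

Let $B=E\rtimes T$ be the image in $G$ of the upper triangular matrices.
We identify the Sylow $p$-subgroup $E$ with the additive group of
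$\FF_q\subset k$. We identify $T$ with the group of nonzero squares of
$\FF_q$, acting on $E$ by multiplication. Put $N=\abs T$, so that $T$ is
the group of $N$th roots of unity in $k$. If $q=p^s$, the additive maps
$y_j\colon e\mapsto e^{p^j}$, $0\le j<s$, extend to a basis of the linear
forms on $V_E$. An element $t$ of $T$ multiplies the coordinate $y_j$ by
$t^{p^j}$. So $T$ acts freely on $V_E\setminus\{0\}$, and $k[V_E]^T$ is
spanned by monomials.

Let $P\ne1$ be a finite $p$-subgroup of $\VZG$. It is elementary abelian,
by Proposition~\ref{abelian}.

\begin{proposition}\label{linear}
There is an embedding $\varphi\colon P\to E$ such that $h\sim\varphi(h)$
for all $h\in P$, and such that its linear extension $V_P\to V_E$
satisfies $f^\alpha=f\circ\varphi$ for all $f\in k[V_E]^T$.
\end{proposition}

\begin{proof}
For $1\ne h\in P$, choose a nonzero $z_h\in E$ with $h\sim z_h$. If $P$ is
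cyclic, send a generator $h$ to $z_h$ and apply Lemma~\ref{value}. So let
$P$ have rank at least $2$. Put
\[ F=(y_0^N)^\alpha,\qquad F_1=(y_{s-1}^N)^\alpha,\qquad
Q=(y_{s-1}^{\,p}y_0^{N-1})^\alpha. \]
Then $Q^N=F_1^pF^{N-1}$, and Lemma~\ref{value} gives
$F(h)=Q(h)=z_h^N\ne0$ for $h\ne1$.

Suppose that $F$, which has degree $N$, is not the $N$th power of a linear
form. Then each irreducible factor of $F$ has multiplicity $a<N$. Its
multiplicity $b$ in $Q$ satisfies $Nb\ge(N-1)a>N(a-1)$, so $b\ge a$. Hence
$Q/F$ is a homogeneous polynomial of degree $p-1$, with value $1$ at each
nontrivial element of $P$. Its values on $P$ therefore sum to $-1$. But,
as in the Chevalley--Warning theorem, the values of a polynomial of degree
less than $(p-1)\dim V_P$ sum to $0$ on $P$. This is a contradiction.

So $F=\ell^N$ for a linear form $\ell$, and $\ell(h)\in Tz_h$ for $h\ne1$.
Thus $\ell$ restricts to an embedding $\varphi\colon P\to E$ with
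$\varphi(h)\sim h$, and $(y_0^N)^\alpha=y_0^N\circ\varphi$. Applying the
Frobenius map to the coefficients gives
$(y_j^N)^\alpha=y_j^N\circ\varphi$ for all $j$. For an invariant monomial
$f$, it follows that $f^\alpha$ and $f\circ\varphi$ have the same $N$th
power, so they differ by a constant factor. By Lemma~\ref{value} they have
the same nonzero value at any $h\ne1$, so they are equal.
\end{proof}

To handle the normalizer of $P$, we need to know how $P$ acts on a small
module. Let $S$ be the $kG$-module of dimension $3$ affording $\Theta_1$
if $q$ is odd, and the natural module of dimension $2$ if $q$ is even.

We shall use the support variety $V_\Gamma(Y)$ of a finitely generated
$k\Gamma$-module $Y$, for a finite group $\Gamma$, with the following
properties (see \cite[Chapter~5]{Ben}). The module $Y$ is projective if
and only if $V_\Gamma(Y)\subseteq\{0\}$. Direct sums and tensor products
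correspond to unions and intersections, and restriction to a subgroup
corresponds to taking the preimage. If $\Gamma$ is a $p$-group,
$V_\Gamma(Y)$ is the support of the finitely generated
$H^*(\Gamma,k)$-module $H^*(\Gamma,Y)$. If $Y$ is indecomposable,
$V_\Gamma(Y)$ is not the union of two nonzero closed homogeneous
subvarieties meeting only in $0$ (Carlson \cite{Car}). The way these are
used below is modelled on \cite{Ben95}.

\begin{proposition}\label{action}
Let $\abs P\ge4$, and let $\varphi$ be as in Proposition~\ref{linear}.
Then $S$ has a basis in which each $h\in P$ acts by an upper unitriangular
matrix whose entries directly above the diagonal all equal $\varphi(h)$.
\end{proposition}

\begin{proof}
For $t\in T$ let $Z_t\subseteq V_P\times V_E$ be the graph of $t\varphi$,
and put $Z_0=V_P\times\{0\}$. Any two of these subspaces meet only in $0$.
We first show that
\begin{equation}\label{support}
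V_{P\times E}(\bar M)\subseteq Z_0\cup\bigcup_{t\in T}Z_t.
\end{equation}
Put $\cH=H^*(P\times E,\bar M)$. We have $k[G/B]=k\oplus\St$, where the
Steinberg module $\St$ is projective over $G$. So
\[ \cH^T=H^*(P\times B,\bar M)\cong
H^*(P\times G,\bar M)\oplus H^*(P\times G,\bar M\otimes\St). \]
Classes of $G$ of positive degree annihilate the second summand. For
$f\in k[V_E]^T$, the element $f-f\circ\varphi$ of $k[V_P\times V_E]$ acts
nilpotently on the first, by \eqref{alpha} and Proposition~\ref{linear}.
Hence $y_j^N(f-f\circ\varphi)$ acts nilpotently on $\cH^T$, for each $j$.

Let $(a,b)$ lie in the support of $\cH$, with $b\ne0$, and let $I$ be the
ideal of its $T$-orbit. The orbit is free, so $\cH/I\cH$ is a direct sum
of nonzero spaces which $T$ permutes regularly. Thus $(\cH/I\cH)^T$ is a
nonzero quotient of $\cH^T$. An invariant polynomial acts on it by its
value at $(a,b)$. Choosing $j$ with $y_j(b)\ne0$, we get
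$f(b)=f(\varphi(a))$ for all invariants $f$. So $b\in T\varphi(a)$, which
proves \eqref{support}.

Decompose $\bar M$ into indecomposable $k[P\times G]$-modules, and let $X$
be the summand containing $\iota$. In the cohomology variety of
$P\times G$ all $Z_t$, $t\in T$, have the same image. It meets the image
of $Z_0$ only in $0$, as the classes $y_j^N$ show. The class $y_0^N$ does
not act nilpotently on $\iota$, so $V_{P\times G}(X)$ does not lie in the
image of $Z_0$. By Carlson's theorem,
\[ \{0\}\ne V_{P\times E}(X)\subseteq\bigcup_{t\in T}Z_t. \]
Since $V_{P\times E}(\St)=Z_0$, the module $X\otimes\St$ is projective.
Hence $\Ind_{P\times B}^{P\times G}X$ is the sum of $X$ and a projective
module.

Let $Y'$ be a nonprojective indecomposable summand of the restriction of
$X$ to $P\times B$. As $p$ does not divide $N$, it is a summand of
$\Ind_{P\times E}^{P\times B}Y$ for an indecomposable summand $Y$ of its
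restriction to $P\times E$. The module $Y$ is not projective, and its
variety lies in a single $Z_t$, by Carlson's theorem. So the $N$
conjugates of $Y$ under $T$ are pairwise nonisomorphic. All are summands
of the restriction of $Y'$, and therefore
$Y'\cong\Ind_{P\times E}^{P\times B}Y$. Consequently
$\Ind_{P\times E}^{P\times G}Y$ is a summand of the sum of $\bar M$ and a
projective module. Tensor with a $kG$-module $C$ and take fixed points
under $G$. As $(\bar M\otimes C)^G\cong kG\otimes_{kG}C$, we find that
\begin{equation}\label{summand}
(Y\otimes C)^E\ \text{ is a summand of }\ C\oplus(\text{free})
\ \text{ as a $kP$-module,}
\end{equation}
where $P$ acts on the second $C$ as a group of units of $\ZZ G$.

Take $C=k$. Since $Y$ is free over $E$, we have
$Y^E=(\sum_{e\in E}e)Y\ne0$. Since $Y$ has no free summand, the sum of the
elements of $P\times E$ annihilates $Y$. So $Y^E$ has no free
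$kP$-summand, and $Y^E\cong k$ by \eqref{summand}. We may therefore take
$Y=kE$, with $(h,e)$ acting as multiplication by $\beta(h)e^{-1}$. Here
$\beta\colon P\to1+J$ is a homomorphism, $J$ being the radical of $kE$.

Now $H^*(P\times E,Y)\cong H^*(P,k)$, so the variety of $Y$ has dimension
$\dim V_P$ and is all of $Z_t$. For $1\ne h\in P$ and $e=t\varphi(h)$, the
module $Y$ is therefore not free over $\gen{(h,e)}$. As $kE$ is free over
$k\gen{1+x}$ for every $x\in J\setminus J^2$, it follows that
$\beta(h)\equiv e\pmod{J^2}$.

Finally take $C=S$. The module $(Y\otimes S)^E$ is $S$ with $h$ acting as
$\beta(h)$. It has no free summand, because $\dim S<\abs P$. By
\eqref{summand} it is isomorphic to the $kP$-module $S$. In a suitable
basis of $S$, each $e\in E$ is upper unitriangular with entries $e$
directly above the diagonal. Elements of $J^2$ have zero entries on and
directly above the diagonal. So $\beta(h)$ has the entries $t\varphi(h)$
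directly above the diagonal, and rescaling the basis removes $t$.
\end{proof}

\section{Finite groups of units in $\ZZ[\PSL(2,q)]$}\label{sec:all}

Let $H$ be a finite subgroup of $\VZG$. We say that an embedding
$\varphi\colon H\to G$ \emph{matches} $h$ if $h\sim\varphi(h)$. It then
matches all conjugates in $H$ of powers of $h$. By (F3), our task is to
find an embedding which matches every element.

Let $\rho$ be the representation of $\ZZ G$ on $S$; it is defined over
$\FF_q$. By Theorem~\ref{ZC1}, an element $h$ of $H$ has order $p$ or is
$p$-regular. In the second case (F4) shows, for $p$-regular $g\in G$, that
\begin{equation}\label{eigen}
h\sim g\iff\rho(h)\text{ and }\rho(g)\text{ have the same eigenvalues.}
\end{equation}
In particular $\rho$ has determinant $1$ on $H$, and the elements of $H$
acting trivially on all composition factors of the $kH$-module $S$ form a
normal $p$-subgroup. Recall that $G$ has one class of involutions. For odd
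$q$ it has two classes of elements of order $p$, given by the squares and
the nonsquares in $E$. Conjugation by an element of
$\PGL(2,q)\setminus G$ interchanges these two and fixes all other classes.

\begin{lemma}\label{borel}
Let $H=P\rtimes K$, where $P\ne1$ is a Sylow $p$-subgroup. Then there is
an embedding $\varphi\colon H\to B$, with $\varphi(P)\le E$ and
$\varphi(K)\le T$, which matches every element.
\end{lemma}

\begin{proof}
Let $\varphi\colon P\to E$ be as in Proposition~\ref{linear}. The class
$\alpha_P(y_0^N)$ is the restriction of $\alpha_H(y_0^N)$, so the
polynomial $(y_0\circ\varphi)^N$ is invariant under $K$. Hence there is a
homomorphism $\tau\colon K\to T$ with
\[ \varphi(chc^{-1})=\tau(c)\varphi(h)\qquad(c\in K,\ h\in P). \]
As $K$ acts faithfully on $P$, the maps $\varphi$ and $\tau$ combine to an
embedding of $H$ into $B$. Every element of $H$ lies in $P$ or is
conjugate into $K$, so it remains to show that $c\sim\tau(c)$ for
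$c\in K$. This is clear if $\abs K\le2$.

Otherwise $\abs P\ge4$, and we use the basis from
Proposition~\ref{action}. It gives the only complete flag stable under
$P$, so $\rho(c)$ is upper triangular. Its diagonal entries $a_i$ satisfy
$a_i/a_{i+1}=t$, where $t=\tau(c)$. If $q$ is even, then $a_1a_2=1$, so
$a_1,a_2$ are the eigenvalues of $\rho(t)$. If $q$ is odd, the entries
$a_2t,a_2,a_2t^{-1}$ have product $1$, and one of them is $1$. So either
$a_2=1$, or $a_2=t^{\pm1}$ has order $3$. In both cases the entries are
$t,1,t^{-1}$ in some order. Now \eqref{eigen} applies.
\end{proof}

For odd $q$, the adjoint representation identifies $\PGL(2,k)$ with
$\mathrm{SO}(3,k)$, and it restricts to $\rho$ on $G$. By Dickson's
theorem (\cite{Dic}; see \cite[Theorem~2.47]{DDT}), a finite subgroup of
$\PGL(2,k)$ is conjugate to a group of upper triangular matrices, or is a
dihedral $p'$-group, or is isomorphic to $A_4$, $S_4$ or $A_5$, or is
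conjugate to $\PSL(2,q_0)$ or $\PGL(2,q_0)$ for a power $q_0$ of $p$. The
four-group counts as dihedral.

\begin{lemma}\label{orthogonal}
Let $q$ be odd and $O_p(H)=1$. Then there is an embedding
$\theta\colon H\to\PGL(2,k)=\mathrm{SO}(3,k)$ such that $\theta(h)$ and
$\rho(h)$ have the same eigenvalues for all $h\in H$.
\end{lemma}

\begin{proof}
Let $S'$ be the direct sum of the composition factors of the $kH$-module
$S$. It is faithful and has determinant $1$. It is self-dual, because its
Brauer character is real. So it carries a nondegenerate invariant
symmetric form, as required, unless a simple summand carries a
nondegenerate invariant alternating form. Suppose that this happens. The
summand then has dimension $2$ and its complement is trivial, so $H$ is an
irreducible subgroup of $\SL(2,k)$. We exclude this by the argument used
for the quaternion group in \cite[Theorem~2.1]{HHK}.

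By Dickson's theorem the image of $H$ in $\PGL(2,k)$ has even order. So
$H$ has an element of order $4$ with central square. Let $\kappa=\pm1$
with $q\equiv\kappa\pmod4$. By Theorem~\ref{ZC1}, all element orders of
$H$ divide $(q-\kappa)/2$. Thus $H$ is a $p'$-group, and the Brauer
character $\lambda$ of the summand is an ordinary irreducible character.
Having degree $2$ and determinant $1$, it is of symplectic type.

As $(q-\kappa)/2\ge4$, the group $G$ has a real-valued irreducible
character $\xi$ of degree $q+\kappa$ with
$\xi(g)=\kappa(\zeta_g+\zeta_g^{-1})$ for all $g\ne1$ of order dividing
$(q-\kappa)/2$ (see \cite[Table~1]{HHK}). Its Schur index is $1$
\cite{Jan}, so it is afforded by a real representation. Hence $\lambda$
has even multiplicity in the restriction $\xi_H$. On the other hand,
$\xi_H-\kappa\lambda$ vanishes on $H\setminus\{1\}$, so it is an integral
multiple of the regular character. This makes the multiplicity odd, a
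contradiction.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $G=\PSL(2,q)$, where $q$ is any prime power. Then every finite
subgroup $H$ of $\VZG$ is conjugate to a subgroup of $G$ by a unit of
$\QQ G$.
\end{theorem}

\begin{proof}
Suppose that $O_p(H)\ne1$. Then $C_H(O_p(H))$ is a normal $p$-subgroup of
$H$, by Corollary~\ref{PQ}. It contains a Sylow $p$-subgroup of $H$, by
Proposition~\ref{abelian}. So the Schur--Zassenhaus theorem and
Lemma~\ref{borel} give the required embedding.

Let $O_p(H)=1$ from now on. If $q$ is even, $\rho$ embeds $H$ into
$\SL(2,q)=G$. It matches the involutions, and by \eqref{eigen} it matches
all other elements. So let $q$ be odd. We take $\theta$ from
Lemma~\ref{orthogonal} and go through Dickson's list.

If $\theta(H)$ is triangular, then $H$ is cyclic, and Theorem~\ref{ZC1}
applies. Suppose that $H$ is a dihedral $p'$-group, with $\gen h$ of index
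$2$. Choose $g\in G$ with $h\sim g$. Some involution of $G$ outside
$\gen g$ inverts $g$, so $h\mapsto g$ extends to an embedding of $H$. It
matches all elements, since those outside $\gen h$ are involutions.

Suppose that $H$ is isomorphic to $A_4$, $S_4$ or $A_5$. The group $G$
always contains $A_4$. It contains $S_4$ if $8$ divides $\abs G$, and
$A_5$ if $5$ divides $\abs G$. So there is an embedding $H\to G$, by (F1).
Any embedding matches the $p$-regular elements of order at most $4$, since
their classes in $G$ are determined by their orders. For $r\in\{3,5\}$ all
subgroups of order $r$ of $H$ are conjugate, so it suffices to match one
element of order $r$. If $H\cong A_5$ and $p\ne5$, we match an element of
order $5$ by applying an outer automorphism of $H$, if necessary. If $p$
divides $\abs H$, we then match an element of order $p$ by conjugating
with $\PGL(2,q)$, which does not affect the $p$-regular elements.

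It remains to treat the case where, after conjugation, $\theta(H)$ is
$\PSL(2,q_0)$ or $\PGL(2,q_0)$. The traces of $\rho$ lie in $\FF_q$, and
on $H$ they include $a^2-1$ for all $a\in\FF_{q_0}$. Each element of
$\FF_{q_0}$ is a sum of two squares, so $\FF_{q_0}\subseteq\FF_q$. If the
degree of this extension is even, then $\PGL(2,q_0)\le G$. If it is odd,
then the $2$-part of $\abs{\PGL(2,q_0)}$ is twice that of $\abs G$, and
$\theta(H)=\PSL(2,q_0)$ by (F1). In either case $\theta$ embeds $H$ into
$G$, and by \eqref{eigen} it matches the $p$-regular elements. After
conjugating with $\PGL(2,q)$, it also matches one class of elements of
order $p$ of $H$.

There is a second such class only if $H\cong\PSL(2,q_0)$. Then $\theta$
sends the two classes into the same class of $G$ exactly when every
element of $\FF_{q_0}$ is a square in $\FF_q$. Let $P$ be a Sylow
$p$-subgroup of $H$, and let $\varphi$ be the embedding of $N_H(P)$ given
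by Lemma~\ref{borel}. The subgroup $\varphi(P)$ of $\FF_q$ has order
$q_0$. It is stable under the subgroup of order $(q_0-1)/2$ of
$\FF_q^\times$, which consists of the nonzero squares of $\FF_{q_0}$. So
it is a line over $\FF_{q_0}$. As $\varphi$ matches the elements of $P$,
the elements of the two classes of $H$ are rationally conjugate to each
other exactly when every element of $\FF_{q_0}$ is a square in $\FF_q$.
This is the same condition as for $\theta$. Since $G$ has just two classes
of elements of order $p$, the second class is matched as well.
\end{proof}

We close with two questions on arbitrary finite groups $G$ which
\S\,\ref{sec:prime} leaves open. Is a unit of order $p^2$ in $\VZG$
rationally conjugate to an element of $G$? Does every torsion unit of
$\VZG$ have the order of some element of $G$? Lemma~\ref{key} controls
only the powers of prime order of the group elements involved, so further
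ideas seem to be needed for both.

\end{document}
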